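\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\syn}{syn}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\title{Reed--Muller Codes Achieve a Polynomial Gap to Capacity\\ for Random Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Reed--Muller code of constant rate $R$ and length $n$ is decodable
on every binary memoryless symmetric channel of capacity at least $R+n^{-c}$,
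where $c>0$ depends only on the distance of $R$ from $0$ and $1$.
Thus Reed--Muller codes have a finite scaling exponent on the binary symmetric
channel. To our knowledge, a polynomial gap was previously known only for
erasures. The proof rests on an entropy bound for a random codeword with an
arbitrary distribution. We apply it to a posterior sample, and to a dual
codeword drawn from the Fourier spectrum of the square root of the output density.
\end{abstract}

\section{Introduction}

Abbe, Hązła and Nachum~\cite{AHN} proved that, after a $\delta$ fraction of its
monomials is deleted, a Reed--Muller (RM) code of small constant rate corrects a
$1/2-\eps$ fraction of random errors under successive decoding. The deletion was
soon shown to be unnecessary for maximum likelihood decoding~\cite{HSS}.
Reeves and Pfister~\cite{RP} then reached every constant rate below capacity with
vanishing bit error, and Abbe and Sandon~\cite{AS} did so with vanishing block error.

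These theorems keep the rate a constant distance below capacity. Random codes of
length $n$ need a distance of only $O(n^{-1/2})$, and polar codes need
$n^{-\Omega(1)}$. The corresponding question for RM codes is raised, for
example, in~\cite{HKOPU,AY}:
\begin{center}
Do RM codes correct random errors at a gap to capacity that is polynomially small in $n$?
\end{center}
We answer it for all binary memoryless symmetric (BMS) channels, including the
binary symmetric channel (BSC).

\begin{theorem}[Cf.~Theorem~\ref{thm:main}]
For every $\rho>0$ there is $c>0$ such that RM codes of length $n$ and rate
$R\in[\rho,1-\rho]$ are decoded with high probability on every BMS channel of
capacity at least $R+n^{-c}$.
\end{theorem}

No monomials are deleted, and the successive decoder of~\cite{AHN} succeeds too.
The theorem also shows that the conditional entropies studied in~\cite{AY,AHN}
are, on average, near $0$ below one critical degree and near $1$ above it
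(Corollary~\ref{cor:twin}).

One expects the theorem to hold for every $c<1/2$. We do not prove this: our
exponent is very small, and Section~\ref{sec:limits} explains why the method
cannot reach $1/2$. We make no claim about efficient decoding.

\subsection{Comparison with earlier work}

On the erasure channel, RM codes achieve capacity by~\cite{KKM}. A polynomial gap
for that channel was conjectured explicitly in~\cite{BLRS}, and the recent
preprint~\cite{Opt} obtains the essentially optimal gap $n^{-1/2+o(1)}$. For
erasures our theorem is therefore weaker than what is known.

On the BSC, Hassani et al.~\cite{HKOPU} showed that the block error passes from
near $0$ to near $1$ in a window of width $n^{-1/2+o(1)}$, but their argument
does not locate the window. The capacity proofs in~\cite{RP,AS,Cam} restrict the
code to subspaces, and the proof in~\cite{ASSV} passes from one degree to the
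next. Each such step changes the rate by about $1/\sqrt{\log n}$, which is the
natural resolution of these arguments. See~\cite{Yet} for a recent further proof
of the capacity theorem. We know of no earlier polynomial bound on the gap for
the BSC.

Several of our tools are borrowed. Lemma~\ref{lem:row} is the boosting argument
of~\cite{Cam} with Finner's inequality in place of a variance bound. We do not
claim it as new; a bit error bound strong enough for a union bound is also
obtained in~\cite{Yet}. Revealing a few coordinates to remove correlations is the
pinning method~\cite{Mon}. Hamming balls serve as small Kakeya-type sets
in~\cite{KLSS}, and Lemma~\ref{lem:flats} uses a block version of this idea.
Lemma~\ref{lem:stable} uses Moreau's regularization~\cite{Mor}, and
Lemma~\ref{lem:containers} is modelled on the container method~\cite{BMS,ST}.
The dual codeword of Section~\ref{sec:dual} is motivated by channel
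duality~\cite{Ren}. The final passage from bit to block error
follows~\cite{KKMPU,AS}.

\section{Background and Notation}

\subsection{Our setting}

Let $G=\F_2^m$ and $n=2^m$. The code $\RM(m,r)$ consists of the evaluations on $G$
of polynomials of degree at most $r$. Its rate is $R(m,r)=\Pr[\Bin(m)\le r]$,
where $\Bin(m)$ counts heads in $m$ fair tosses. It is invariant under affine
bijections of $G$, its minimum distance is $2^{m-r}$, and its dual is
$\RM(m,m-r-1)$. We identify a binary word with its support and transmit it as a
vector of signs.

A BMS channel is described by the law of a \emph{reliability} $a\in[0,1]$. On
input $X\in\{\pm1\}$ it draws $a$, then a sign $\zeta$ of mean $a$, and outputs
$a$ and $y=X\zeta$. We write $Y=ay$, which is a sufficient statistic, and call
$\xi=a\zeta=XY$ the \emph{noise}. The capacity and the Bhattacharyya parameter are
\[
 C=1-\E h\Big(\frac{1-a}{2}\Big)=\E\log(1+\xi),\qquad Z=\E\sqrt{1-a^2}.
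\]
Decreasing $a$, possibly at random, degrades the channel.

From now on $X\in\{\pm1\}^G$ is a uniform codeword of $\RM(m,r)$ and $Y$ is the
output. The noise variables $\xi_x$ are i.i.d.\ and independent of $X$. The
posterior gives a codeword $X'$ weight $\pi_Y(X')\propto\prod_x(1+X'_xY_x)$. Put
\[
 \phi=\E[X\mid Y],\qquad e_x=\E[X_x\mid Y_{G\setminus x}],\qquad M=\E e_x^2 .
\]
By Bayes' rule,
\begin{equation}\label{eq:bayes}
 \phi_x=\frac{Y_x+e_x}{1+Y_xe_x},\qquad e_x=\frac{\phi_x-Y_x}{1-\phi_xY_x}.
\end{equation}

We also recall the setting of~\cite{AY,AHN}. A uniform polynomial with
coefficients $(U_A)_{A\subseteq[m]}$ is transmitted, the sets $A$ are ordered
with larger sets first, and $H_A=H(U_A\mid Y,U_{<A})$. \emph{Successive decoding}
of $\RM(m,r)$ fixes $U_A=0$ for $|A|>r$ and guesses the other coefficients in
this order, each by the MAP rule given the earlier guesses.

\subsection{Miscellaneous notation}

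Logarithms and entropies are binary, except that $\ln$ and the divergence
$D(\cdot\|\cdot)$ use base $e$. The function $h$ is the binary entropy, and
$t_+=\max(t,0)$. Norms and Lipschitz constants on $\mathbb R^G$ are Euclidean.
A \emph{flat} is an affine subspace. In Sections~\ref{sec:outline}
and~\ref{sec:proof} we fix $0<\rho<1/2$, assume $R=R(m,r)\in[\rho,1-\rho]$, and
take $m$ large. In particular $r=m/2+O(\sqrt m)$. Implied constants may depend
on $\rho$.

\section{Preliminaries}

The three inequalities below are standard; see~\cite{Fin,Mar,BLM}, respectively.

\begin{fact}\label{fac:standard}\mbox{}
\begin{enumerate}
\item (Finner) Let $f_j\ge0$ be functions of independent variables, with weights
$\alpha_j\ge0$. If for each variable the functions that depend on it have total
weight at most $1$, then $\E\prod_jf_j^{\alpha_j}\le\prod_j(\E f_j)^{\alpha_j}$.
\item (Marton) A law $\nu$ on $\{0,1\}^k$ and a product law $\nu^*$ can be coupled
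with expected Hamming distance at most $\sqrt{kD(\nu\|\nu^*)/2}$.
\item If $f$ is a $b$-Lipschitz function of a standard Gaussian vector, then
$\E e^{t(f-\E f)}\le e^{t^2b^2/2}$ for all $t$.
\end{enumerate}
\end{fact}

If each of $k$ variables satisfies the last bound and has mean zero, their
maximum has mean at most $b\sqrt{2\ln k}$. We also use the binomial estimates
\begin{equation}\label{eq:binom}
 \tfrac1{20}e^{-20t^2/k}\le\Pr[\Bin(k)\ge k/2+t]\le e^{-2t^2/k}.
\end{equation}
The upper bound holds for all $t\ge0$, and the lower bound for large $k$ and
$0\le t\le k/10$.

\begin{theorem}[Sberlo and Shpilka~\cite{SS}, see also Section~3 of~\cite{AS}]\label{thm:weights}
For $1\le j\le r$, the logarithm of the number of words of $\RM(m,r)$ of weight at
most $2^{m-j}$ is $O\big(m^4+m^2\binom{m-j+1}{\le r-j+1}\big)$.
\end{theorem}

The inequalities $1-t^2\le h(\frac{1-t}2)\le\sqrt{1-t^2}$ and Jensen's inequality
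give the following.

\begin{fact}\label{fac:channel}
If $\rho\le C\le1-\rho/2$, then $\rho\le\E a^2\le1-\rho^2/4$. Consequently $Z$ and
$\E a$ are at most $2^{-z}$, where $z:=-\frac12\log(1-\rho^2/4)$.
\end{fact}

Finally, we need a coarse form of the capacity theorem, proved in
Section~\ref{sec:remaining}.

\begin{lemma}\label{lem:row}
On a BMS channel of capacity at least $R(k,d)+\eta$, the code $\RM(k+j,d)$ has
maximum likelihood block error at most $2^{k+j}\exp(-2^j\eta/4)$.
\end{lemma}

\section{Our Result}

\begin{theorem}\label{thm:main}
For every $0<\rho<1/2$ there are $c>0$ and $m_0$ with the following property.
Let $m\ge m_0$ and let $\RM(m,r)$ have rate $R\in[\rho,1-\rho]$. On every BMS
channel of capacity at least $R+n^{-c}$, the block error probability is at most
$\exp(-c\,2^{m-r})$, under both maximum likelihood and successive decoding.
\end{theorem}

On a BSC with noise bounded away from $0$, the error bound is optimal up to the
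value of $c$, since $2^{m-r}$ is the minimum distance. The next statement is an
averaged form of the conjecture of~\cite{AY} that the twin-RM code is the RM code.

\begin{corollary}\label{cor:twin}
For every $0<\rho<1/2$ there is $c>0$ such that the following holds for large $m$.
Take a BMS channel of capacity $C\in[\rho,1-\rho]$, and let $r^*$ be the least
degree with $R(m,r^*)\ge C$. Then
\[
 \sum_{|A|<r^*}H_A+\sum_{|A|>r^*}(1-H_A)\le n^{1-c}.
\]
\end{corollary}

\section{Proof Outline}\label{sec:outline}

A random linear code has about $2^{n(R-1+h(p))}$ words of relative weight $p$.
RM codes have many more, for example words supported on a hyperplane. Our main
tool says that any such excess is betrayed by a few coordinates: once they are
revealed, some of the other coordinates become much more likely to equal $1$.

\begin{theorem}\label{thm:count}
There is $K=K(\rho)\ge1$ such that for every $\delta>0$ there is $c_1\in(0,1/2]$
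with the following property for large $m$. Let $w$ be a random word of
$\RM(m,r)$, with any distribution. Then there is $P\subseteq G$ with
$|P|\le n^{1-c_1}$ such that the variables $q_x=\Pr[w_x=1\mid w_P]$ satisfy
\begin{align}
 H(w)&\le n^{1-c_1}+K\sum_x\E q_x^{3/2},\label{eq:sparse}\\
 H(w)&\le n\big(R-1+h(p)\big)_++\delta n+\sum_x\Pr[q_x>p]
 \qquad\text{for all }0\le p\le1/2.\label{eq:dense}
\end{align}
\end{theorem}

We now fix the constants. With $z$ as in Fact~\ref{fac:channel}, let
\[
 q_0=(z/2K)^2,\qquad J_0=\tfrac12\big(q_0\rho^4/256\big)^2 .
\]
Choose $0<\delta\le\rho/2$ with $h(\delta)+\delta\le\frac12\min(J_0,q_0z)$. Take
$c_1$ from Theorem~\ref{thm:count} and put
\[
 \eps=n^{-c_1/300},\qquad\text{so that}\qquad n^{1-c_1}=\eps^{300}n.
\]

To use Theorem~\ref{thm:count}, we must show that revealing a few coordinates
tells us almost nothing about our random words. This is true after a slight
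degradation of the channel.

\begin{lemma}\label{lem:stable}
A BMS channel of capacity at least $R+\eps$ has a degraded version with
$R+\eps/2\le C\le R+\eps$ and $a\le1-\eps^2$, for which the following hold.
\begin{enumerate}
\item There is an $\eps^{-88}$-Lipschitz map $\mu:[-1+\eps^2,1-\eps^2]^G\to[-1,1]^G$
with $\E\|\mu(Y)-\phi\|^2=O(\eps^{20}n)$. It commutes with affine permutations of
the coordinates and with multiplication by codewords.
\item The vector $\xi$ is the image of a standard Gaussian vector under a
$2\eps^{-6}$-Lipschitz map.
\item If $|P|\le\eps^{90}n$, then $\E\big\|\E[X\mid Y,X_P]-\phi\big\|^2=O(\eps^{20}n)$.
\end{enumerate}
\end{lemma}

The next two lemmas concern this degraded channel. The first says that the other
outputs carry a constant amount of information about each bit.

\begin{lemma}\label{lem:dual}
$M\ge q_0/4$.
\end{lemma}

If this failed, the Fourier spectrum of the square root of the output density
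would consist of sparse, evenly spread dual codewords. By~\eqref{eq:sparse} there
are too few of them to distinguish the output from uniform. Above the rate of the
code, however, the output is far from uniform.

For the second lemma, draw $X'$ from $\pi_Y$, independently of $X$ given $Y$. Let
$w$ be the codeword that marks where $X$ and $X'$ differ, and let $q=\Pr[w_x=1]$.

\begin{lemma}\label{lem:primal}
$q=O(\eps^{10})$.
\end{lemma}

Here $w$ is correlated with the noise, which forces it to have large entropy.
The lower bound exceeds~\eqref{eq:dense} unless $M$ or $q$ is small, and it
exceeds~\eqref{eq:sparse} if $q$ is small but not tiny.
Theorem~\ref{thm:weights} then finishes the proof.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Large flats and small sets}

We first show that dependencies which are visible on a typical flat of dimension
almost $m$ are explained by a polynomially small fraction of the coordinates.

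\begin{lemma}\label{lem:flats}
For every $0<\gamma<1$ there is $c_2>0$ such that, for large $m$, there are an
integer $D\in[(1-\gamma)m,m)$ and a set $B\subseteq G$ with $|B|\le n^{1-c_2}$
having the following property. For every random $w\in\{0,1\}^G$ and every random
variable $\Theta$,
\[
 2^{-D}H(w_F\mid\Theta,F)\ge H(w_x\mid\Theta,w_{gB},g,x)-n^{-c_2}.
\]
Here $F$ is a uniform $D$-dimensional flat, $x$ is a uniform point and $g$ is a
uniform affine bijection, independent of each other and of $(w,\Theta)$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil3/\gamma\rceil$, $s=\lfloor m/(\ell+1)\rfloor$,
$s'=\lfloor(1-\gamma/3)s\rfloor$ and $D=\ell s'$. Mark $\ell+1$ disjoint blocks of
$s$ coordinates in $G$, and split the coordinates of $\F_2^D$ into $\ell$ blocks
of size $s'$. By the Gilbert--Varshamov bound there is $\alpha=\alpha(\gamma)>0$
for which a linear code exists with length $\lceil(1/2-\alpha)s\rceil$, dimension
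at least $(1/2+\alpha)s'$ and distance at least $2\alpha s$.

Let $B$ consist of the points of $G$ in which some block has weight at most
$(1/2-\alpha)s$. Call a point of $G$ or of $\F_2^D$ \emph{typical} if each of its
blocks has relative weight within $\alpha$ of $1/2$. By~\eqref{eq:binom}, the set
$B$ and the two sets of atypical points have density $n^{-\Omega(1)}$.

Order the possible values of a block by weight, breaking ties arbitrarily. Order
$\F_2^D$ lexicographically by blocks. We claim that for typical $x\in G$ and
typical $y\in\F_2^D$ there is an affine injection $\iota:\F_2^D\to G$ with
\begin{equation}\label{eq:embed}
 \iota(y)=x,\qquad\iota(y')\in B\quad\text{for all }y'<y.
\end{equation}
Put $\iota(y+v)=x+\Lambda v$, where the linear map $\Lambda$ treats block $b$ of
$v$ as follows.
\begin{itemize}
\item The coordinates where $y$ is $1$ are encoded with our code. The result is
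written into coordinates of block $b$ where $x$ is $1$.
\item The coordinates where $y$ is $0$ are copied into distinct coordinates of
block $b+1$ where $x$ is $0$.
\end{itemize}
Typicality gives enough room. The target sets are disjoint, so $\Lambda$ is injective.

Let $y'<y$, and let $b$ be the first block in which they differ. In that block
$y'$ is no heavier than $y$, so it has a $0$ where $y$ has a $1$. Hence, in block
$b$, at least $2\alpha s$ ones of $x$ are turned off in $\iota(y')$. No zero of
that block is turned on, because $y$ and $y'$ agree in all earlier blocks. The
weight of the block is thus at most $(1/2-\alpha)s$, which proves~\eqref{eq:embed}.

Write $F$ as the image of a uniform affine injection $\jmath$. By the chain rule,
\[
 H(w_F\mid\Theta,F)=\sum_yH\big(w_{\jmath(y)}\mid(w_{\jmath(y')})_{y'<y},\Theta,\jmath\big).
\]
For fixed typical $x$ and $y$, the map $g\circ\iota$ is distributed as $\jmath$.
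By~\eqref{eq:embed}, the term of $y$ is at least $H(w_{g(x)}\mid w_{gB},\Theta,g)$.
Average over $x$ and $y$. The atypical points cost at most $n^{-c_2}$ for a
suitable $c_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

Apply Lemma~\ref{lem:flats} with a constant $\gamma\le1/800$ that is small in
terms of $\delta$, and let $i=m-D\le\gamma m$.

\paragraph{Choosing $P$.}
Let $P_k=g_1B\cup\dots\cup g_kB$ for independent uniform affine bijections $g_j$.
The numbers $h_k=H(w_x\mid w_{P_k},g_1,\dots,g_k,x)$ decrease and lie in $[0,1]$.
So $h_k-h_{k+1}\le2n^{-c_2/2}$ for some $k\le n^{c_2/2}$. Apply
Lemma~\ref{lem:flats} with $\Theta=(w_{P_k},g_1,\dots,g_k)$. By averaging, there
are a set $P$ with $|P|\le n^{1-c_2/2}$ and a $D$-dimensional subspace, whose
cosets $F$ we call \emph{rows}, such that
\begin{equation}\label{eq:tc}
 \sum_F\Big(\sum_{x\in F}H(w_x\mid w_P)-H(w_F\mid w_P)\Big)\le3n^{1-c_2/2}.
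\end{equation}

\paragraph{From rows to the whole word.}
Choose coordinates $(v,y)\in\F_2^i\times\F_2^D$ in which the rows are the sets of
constant $v$. Write
\[
 w=\sum_{A\subseteq[D]}w_A(v)\prod_{j\in A}y_j,\qquad w_A\in\RM(i,r-|A|).
\]
Let $\syn_d(w_F)$ be the list of coefficients of degree above $d$ in the row $F$.
This is the syndrome of $w_F$ with respect to $\RM(D,d)$. Put
\[
 \kappa_d=R(i,r-d),\qquad\Gamma_d=\sum_FH\big(w_F\mid\syn_d(w_F),w_P\big),\qquad\Gamma_{-1}=0.
\]
The functions $w_A$ with $|A|=d$ are determined by their values on any translate
of an information set of $\RM(i,r-d)$. A uniform translate contains each $v$ with
probability $\kappa_d$. Exposing the coefficients in order of decreasing degree
and averaging over translates gives
\begin{equation}\label{eq:layers}
 H(w\mid w_P)\le\sum_{d=0}^D\kappa_d(\Gamma_d-\Gamma_{d-1})
 =\sum_{d=0}^D(\kappa_d-\kappa_{d+1})\Gamma_d .
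\end{equation}

\paragraph{One row.}
Let $p_d\le1/2$ be the largest noise level of a BSC on which $\RM(D,d)$ has block
error at most $1/n$. It is nonincreasing in $d$. We claim that
\begin{equation}\label{eq:Gamma}
 \Gamma_d\le\sum_x\E\big[h(q_x)\mathbf 1_{q_x>p_d}\big]+n^{1-\Omega(1)}.
\end{equation}
Condition on $w_P$. By Marton's inequality, couple $w_F$ with a word $w_F^*$ that
has independent coordinates and the same marginals. By~\eqref{eq:tc} and
concavity, the entropies of the differences $w_F+w_F^*$ add up to
$n^{1-\Omega(1)}$. After revealing these differences, it remains to bound
$H(w_F^*\mid\syn_d(w_F^*))$.

Reveal the coordinates with $q_x>p_d$, at the cost shown in~\eqref{eq:Gamma}. The
remaining word can be turned into BSC$(p_d)$ noise by adding independent noise.
This cannot decrease its entropy given the syndrome. By Fano's inequality that
entropy is at most $2$. Summing over the $2^i$ rows proves~\eqref{eq:Gamma}.

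\paragraph{Proof of~\eqref{eq:sparse}.}
Let $q_1=q_1(\rho)$ be a small constant and $c_3=10^{-5}$. For
$n^{-c_3}\le t\le q_1$ put
\[
 d(t)=\Big\lfloor r-\tfrac i2+\tfrac1{40}\sqrt{m\ln(1/t)}\Big\rfloor,\qquad
 j=\lceil\log(12m/t)\rceil,\qquad k=D-j.
\]
Then $k\ge m/2$ and $d(t)+1-k/2\le\frac1{20}\sqrt{m\ln(1/t)}$.
By~\eqref{eq:binom},
\[
 1-R(k,d(t))\ge t^{1/10}/20\ge h(t)+t.
\]
Lemma~\ref{lem:row} with $\eta=t$ now gives $p_{d(t)}\ge t$. Also, since
$i\le m/800$, \eqref{eq:binom} gives $\kappa_{d(t)+1}\le t$.

Substitute~\eqref{eq:Gamma} into~\eqref{eq:layers}. A coordinate with
$n^{-c_3}\le q_x\le q_1$ contributes only for $d>d(q_x)$. Its total contribution
is at most $q_xh(q_x)=O(q_x^{3/2})$. A coordinate with $q_x>q_1$ contributes at
most $1\le(q_x/q_1)^{3/2}$, and one with $q_x<n^{-c_3}$ at most $h(n^{-c_3})$.
Since $H(w)\le|P|+H(w\mid w_P)$, we obtain~\eqref{eq:sparse}, with $K$ depending
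only on $\rho$.

\paragraph{Proof of~\eqref{eq:dense}.}
Let $d_*$ be the largest degree with $R(D,d_*)\le1-h(p)-\delta/4$. If there is
none, then~\eqref{eq:dense} follows from $H(w)\le Rn$. Lemma~\ref{lem:row} with
$j=O(\log m)$ gives $p_{d_*}\ge p$, because removing $j$ variables changes the
rate by $O(j/\sqrt m)$. Hence $\Gamma_{d_*}\le\sum_x\Pr[q_x>p]+o(n)$.

For $d>d_*$ use $\Gamma_d-\Gamma_{d-1}\le2^i\binom Dd$. With independent
$\beta_1\sim\Bin(D)$ and $\beta_2\sim\Bin(i)$, \eqref{eq:layers} becomes
\[
 H(w\mid w_P)\le\Gamma_{d_*}+n\Pr[\beta_1>d_*,\ \beta_1+\beta_2\le r].
\]
By Chebyshev's inequality, $|\beta_2-i/2|\le\gamma^{1/3}\sqrt m$ except with
probability $\gamma^{1/3}$. Each value of $\beta_1$ has probability
$O(m^{-1/2})$. So the event $\{\beta_1+\beta_2\le r\}$, which has probability $R$,
differs from $\{\beta_1\le r-i/2\}$ on a set of probability $O(\gamma^{1/3})$.
The probability in the last display is therefore at most
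$(R-R(D,d_*))_++O(\gamma^{1/3})$. Finally,
$R(D,d_*)=1-h(p)-\delta/4-o(1)$, and~\eqref{eq:dense} follows for small $\gamma$.
\qed

\subsection{Proof of Lemma~\ref{lem:stable}}

\paragraph{The channel.}
Scale the reliability so that the capacity is $R+\eps$. Cap it at a value $a^*$
with $\Pr[a\ge a^*]\ge\eps^2\ge\Pr[a>a^*]$. Then, with probability $\eps^2$,
multiply it by an independent uniform element of $[0,1]$. Let $W_k$ be the channel
obtained by multiplying the result by
\[
 t_k=(1-\eps^2)(1-\sigma)^k,\qquad\sigma=\eps^{22},\qquad0\le k\le\eps^{-20}.
\]
The total loss of capacity is at most $2\eps^2+h(\eps^2)\le\eps/2$.

The noise of $W_k$ lies in $[-t_ka^*,t_ka^*]$, and its law dominates $\eps^6/2$
times Lebesgue measure on that interval. Its quantile function is therefore
$2\eps^{-6}$-Lipschitz, which gives item~2.

The quantity $\E\phi_x^2$ decreases with $k$ and lies in $[0,1]$. So for some $k$
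it changes by $O(\eps^{20})$ between $W_{k-1}$ and $W_{k+1}$. We choose this $W_k$.

\paragraph{An unbiased estimate.}
Let $Y^+$ and $Y^-$ be the outputs of two consecutive channels, with $Y^+$ the
better one, and let $\phi^\pm$ be the posterior means. We may generate $Y^-$ from
$Y^+$ as follows. Replace each coordinate with probability $\sigma$ by an
independent sample from its marginal law, and then multiply all coordinates by
$1-\sigma$. Let $I_x$ indicate that $x$ was replaced, and let $\theta=\E a^2\ge\rho$
for the better channel. By Bayes' rule,
\[
 \E[I_xY^+_x\mid X,Y^-]=\frac{\sigma\theta X_x}{1+X_xY^-_x}
 =\sigma\theta\,\frac{X_x-Y^-_x}{1-(Y^-_x)^2}.
\]
Define
\[
 \hat X_x=Y_x^-+\frac{\big(1-(Y_x^-)^2\big)I_xY_x^+}{\sigma\theta}.
\]
Given $(X,Y^-)$, these variables are independent, have means $X_x$, and are
bounded by $b=\eps^{-23}$. By Hoeffding's lemma, for every $v\in[-1,1]^G$ that is
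a function of $Y^-$,
\begin{equation}\label{eq:test}
 \E\exp\big(t\langle v,\hat X-X\rangle\big)\le\exp(t^2b^2n/2).
\end{equation}
Note that the posterior of $X$ given $(Y^+,Y^-,I)$ is $\pi_{Y^+}$.

\paragraph{Item 1.}
Let $\lambda=\eps^{86}$. Define $\mu(Y)$ to be the mean of the distribution $\nu$
on codewords that minimizes
\[
 D(\nu\|\pi_Y)+\tfrac\lambda2\|\text{mean of }\nu\|^2 .
\]
The minimizer is unique, so $\mu$ has the stated symmetries. Put
$\mathsf h_x=\operatorname{artanh}Y_x$. Then $\mu$ maximizes a $\lambda$-strongly
concave function of the mean plus $\langle\mathsf h,\mu\rangle$. For two inputs
this gives $\lambda\|\mu-\mu'\|^2\le\langle\mathsf h-\mathsf h',\mu-\mu'\rangle$.
Hence $\mu$ is $\lambda^{-1}\eps^{-2}$-Lipschitz in $Y$. Comparing $\nu$ with
$\pi_Y$ gives
\[
 D(\nu\|\pi_Y)\le\lambda n/2,\qquad\|\mu\|\le\|\phi\|.
\]

Use the pair $(W_k,W_{k+1})$, so that $Y^+=Y$, and take $v=\phi^-$. The Gibbs
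variational inequality says that
\[
 t\langle v,\hat X-\mu\rangle\le D(\nu\|\pi_Y)+\ln\sum_{X'}\pi_Y(X')e^{t\langle v,\hat X-X'\rangle}.
\]
Take expectations, and apply Jensen's inequality and~\eqref{eq:test} with
$t=\sqrt\lambda/b$. Since $\E\langle v,\hat X\rangle=\E\|v\|^2$, we get
$\E\langle v,\mu\rangle\ge\E\|v\|^2-\eps^{20}n$. Therefore
\[
 \E\|\mu-v\|^2\le\E\|\phi\|^2-\E\|v\|^2+2\eps^{20}n=O(\eps^{20}n).
\]
Also $\E\|\phi-v\|^2=\E\|\phi\|^2-\E\|v\|^2=O(\eps^{20}n)$, which completes item~1.

\paragraph{Item 3.}
Use the pair $(W_{k-1},W_k)$, so that $Y^-=Y$. For each possible value $\omega$ of
$X_P$, let $v^\omega=\E[X\mid Y,X_P=\omega]$. By~\eqref{eq:test},
\[
 \E\max_\omega|\langle v^\omega,\hat X-X\rangle|=O\big(b\sqrt{n(|P|+1)}\big)=O(\eps^{20}n).
\]
By Jensen's inequality, the same bound holds with $\phi^+$ in place of $X$. So
$v=v^{X_P}$ satisfies
\[
 \E\|v\|^2=\E\langle v,X\rangle\le\E\langle v,\phi^+\rangle+O(\eps^{20}n).
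\]
It follows that $\E\|v\|^2\le\E\|\phi^+\|^2+O(\eps^{20}n)$. Finally,
$\E\|v-\phi\|^2=\E\|v\|^2-\E\|\phi\|^2=O(\eps^{20}n)$. \qed

\medskip
For the rest of this section we work with the channel of Lemma~\ref{lem:stable}.
Fact~\ref{fac:channel} applies to it. We record a consequence of item~2.

\begin{corollary}\label{cor:hom}
Let $f(\xi)\in\mathbb R^G$ be $\eps^{-100}$-Lipschitz, with all coordinates having
mean $\bar f$. Let $\Theta$ take at most $2^{\eps^{240}n}$ values and be coupled
with $\xi$ in any way. Then
\[
 \sum_x\E\big|\E[f_x\mid\Theta]-\bar f\big|=O(\eps^{14}n).
\]
\end{corollary}

\begin{proof}
The sum equals $\E\sum_xs_x(\Theta)(f_x-\bar f)$ for suitable signs $s_x(\Theta)$.
For each fixed value of $\Theta$, the inner sum is a centered
$2\eps^{-106}\sqrt n$-Lipschitz function of a Gaussian vector. Bound it by its
maximum over all values.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:dual}}\label{sec:dual}

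Let $\mathcal D=\RM(m,m-r-1)$ be the dual code. Its rate also lies in
$[\rho,1-\rho]$. Given a family $\cS$ of subsets of $G$, call $v\in\mathcal D$
\emph{spread} if
\[
 |v\cap S|\le q_0|S|+\eps^2n\qquad\text{for all }S\in\cS .
\]

\begin{lemma}\label{lem:containers}
There is a family $\cS$ with $\emptyset\in\cS$ and $\log|\cS|\le\eps^{260}n$ such that
\[
 \Sigma:=\sum_{v\text{ spread}}2^{-z|v|}\le2^{5K\eps^2n}.
\]
\end{lemma}

\begin{proof}
Start from $\cS=\{\emptyset\}$, and suppose the bound fails for the current
family. Draw a spread word $v$ with probability $2^{-z|v|}/\Sigma$. Then
$\log\Sigma=H(v)-z\E|v|$. Apply Theorem~\ref{thm:count} to $v$, and let
$S=S(v_P)=\{x:q_x>2q_0\}$. Outside $S$ we have $Kq_x^{3/2}\le zq_x$.
So~\eqref{eq:sparse} gives
\[
 \log\Sigma\le n^{1-c_1}+K\E|v\cap S|,
\]
and hence $\E|v\cap S|>4\eps^2n$. Since $q_0\E|S|\le\frac12\E|v\cap S|$, the
variable $|v\cap S|-q_0|S|$ has mean above $2\eps^2n$. It therefore exceeds
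$\eps^2n$ with probability at least $\eps^2$.

Add to $\cS$ all possible values of $S$, of which there are at most $2^{|P|}$.
This multiplies $\Sigma$ by at most $1-\eps^2$. Since always $1\le\Sigma\le2^n$,
the process stops within $n/\eps^2$ rounds.
\end{proof}

Given the reliabilities, the output signs $y\in\{\pm1\}^G$ have density
\[
 L(y)=\E_X\prod_x(1+a_xX_xy_x)=\sum_{v\in\mathcal D}a^vy^v
\]
with respect to the uniform measure, where $a^v=\prod_{x\in v}a_x$. Let
$\psi=\sqrt L$. We write $\|\cdot\|_2$ for the $L^2$ norm under the uniform
measure, so that $\|\psi\|_2=1$. The function $\psi$ is invariant under
multiplication by codewords, so $\hat\psi$ is supported on $\mathcal D$. Given
$a$, let $u\in\mathcal D$ be drawn with probability $\hat\psi(u)^2$.

\begin{lemma}\label{lem:spectral}
Let $|P|\le\eps^{240}n$, and let $S\subseteq G$ be a function of $u_P$. Then
\[
 \E|u\cap S|\le2M\E|S|+O(\eps^7n).
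\]
\end{lemma}

\begin{proof}
Let $\Pi_\omega$ be the projection onto the characters $v$ with $v_P=\omega$.
Let $f^x$ denote $f$ with the sign $y_x$ flipped, and let $\Delta_xf=(f-f^x)/2$,
which is the projection onto the characters containing $x$. Put
\[
 \tau_x=\frac{\psi-\psi^x}{\psi+\psi^x}=\tau(Y_xe_x),\qquad
 \tau(t)=\frac t{1+\sqrt{1-t^2}}.
\]
The second equality holds because $L/L^x=(1+Y_xe_x)/(1-Y_xe_x)$. Since
$\tau_x^x=-\tau_x$, we have $\Delta_x\psi=\Delta_x(\tau_x\psi)$. Hence
\begin{equation}\label{eq:mult}
 \Pr[u_P=\omega,\,u_x=1\mid a]=\|\Pi_\omega\Delta_x\psi\|_2^2\le\|\Pi_\omega(\tau_x\psi)\|_2^2 .
\end{equation}

We approximate $\tau_x$ by replacing $\phi$ with $\mu$ in~\eqref{eq:bayes}:
\[
 T_x(Y)=\tau\Big(Y_x\,\frac{\mu_x(Y)-Y_x}{1-\mu_x(Y)Y_x}\Big).
\]
On our domain $|\tau'|\le\eps^{-1}$. The fraction has derivative at most
$2\eps^{-2}$ in $\mu_x$ and at most $\eps^{-4}$ in $Y_x$. So $T$ is
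$O(\eps^{-91})$-Lipschitz and $\sum_x\E(T_x-\tau_x)^2=O(\eps^{14}n)$. Moreover
$T(Y)=T(\xi)$, and $\E T_x^2\le M+O(\eps^7)$ because $|\tau_x|\le|e_x|$.

Let $T^\circ$ be $T$ evaluated after setting the coordinates of $Y$ in $P$ to
zero. Then $\|T^\circ-T\|^2=O(\eps^{58}n)$. Multiplication by $T_x^\circ$ commutes
with $\Pi_\omega$, so the right side of~\eqref{eq:mult} is at most
\[
 2\|T_x^\circ\,\Pi_\omega\psi\|_2^2+2\big\|\Pi_\omega\big((\tau_x-T_x^\circ)\psi\big)\big\|_2^2 .
\]
Sum over $\omega$ and $x\in S(\omega)$, and average over $a$. The second terms
contribute at most $2\sum_x\E(\tau_x-T_x^\circ)^2=O(\eps^{14}n)$.

For the first terms, average $(\Pi_\omega\psi)^2$ over $y_P$. By Parseval's
identity in the variables $y_P$, this defines a joint law of a variable
$\Theta=\omega$ and of $y_{G\setminus P}$, given $a$. Its marginals are the laws
of $u_P$ and of the channel output off $P$. Extend it to a coupling of $\Theta$
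with $(X,Y)$. The first terms then contribute
\[
 2\E\sum_{x\in S(\Theta)}(T_x^\circ)^2\le2M\E|S|+O(\eps^7n),
\]
by Corollary~\ref{cor:hom} applied to $f_x=T_x^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Suppose $M<q_0/4$, and take $\cS$ from Lemma~\ref{lem:containers}. Sample
$\lfloor\eps^{240}n\rfloor$ independent uniform points, forming a set $P$. From
$u_P$ we can estimate all the numbers $|u\cap S|$ for $S\in\cS$. By Hoeffding's
inequality the largest error has mean $O(\eps^{10}n)$. Apply
Lemma~\ref{lem:spectral} to the set that maximizes the estimate of
$|u\cap S|-2M|S|$. This gives
\[
 \E\max_{S\in\cS}\big(|u\cap S|-2M|S|\big)=O(\eps^7n).
\]
The maximum is nonnegative. By Markov's inequality, with probability $1-o(1)$ the
word $u$ lies in
\[
 \cU=\big\{v\in\mathcal D:\ |v\cap S|\le q_0|S|/2+\eps^2n/2\text{ for all }S\in\cS\big\}.
\]

Let $\chi$ be the projection of $\psi$ onto the characters in $\cU$. The sum of
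two words of $\cU$ is spread. Since $\|\chi\|_2\le1$, the Schur test gives
\[
 \E_y[L\chi^2]=\sum_{v,v'\in\cU}\hat\psi(v)\hat\psi(v')a^{v+v'}\le\sum_{v\text{ spread}}a^v,
\]
where $\E_y$ is the uniform average. The right side has mean at most $\Sigma$,
because $\E a\le2^{-z}$. Let $\Lambda=2^{\eps n/4}$. Split according to whether
$L\ge\Lambda$ and apply Cauchy--Schwarz:
\[
 1-o(1)=\Pr[u\in\cU]=\E_a\E_y[\chi\psi]\le\sqrt{\Sigma/\Lambda}+\sqrt{\Pr[L<\Lambda]}.
\]
The last probability is over the actual channel output.

The first term is $o(1)$ by Lemma~\ref{lem:containers}. For the second, the
transmitted codeword alone gives
\[
 \log L\ge\sum_x\log(1+\xi_x)-Rn.
\]
The right side has mean $n(C-R)\ge\eps n/2$ and variance $O(n)$. So the second
term is $o(1)$ as well, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:primal}}

The pairs $(X,Y)$ and $(X',Y)$ have the same law, and
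$1-2q=\E\phi_x^2\ge\E a^2\ge\rho$.

\paragraph{Upper bounds on $H(w)$.}
Apply Theorem~\ref{thm:count} to $w$. Given $(Y,X_P,X_P')$, the words $X$ and $X'$
are independent, with means $\E[X\mid Y,X_P]$ and $\E[X'\mid Y,X'_P]$. By items~1
and~3 of Lemma~\ref{lem:stable}, both means are within $O(\eps^{20}n)$ of $\mu(Y)$
in mean squared norm. Since $1-2q_x=\E[X_xX_x'\mid w_P]$ and
$\mu_x(Y)^2=\mu_x(\xi)^2$,
\[
 \sum_x\E\big|1-2q_x-\E[\mu_x(\xi)^2\mid w_P]\big|=O(\eps^{10}n).
\]
Corollary~\ref{cor:hom} now gives $\sum_x\E|q_x-q|=O(\eps^{10}n)$. We
use~\eqref{eq:sparse}, and~\eqref{eq:dense} with $p=q+\delta\le1/2$:
\begin{align}
 H(w)/n&\le Kq^{3/2}+O(\eps^{10}),\label{eq:up1}\\
 H(w)/n&\le\big(R-1+h(q)\big)_++h(\delta)+\delta+o(1).\label{eq:up2}
\end{align}

\paragraph{Lower bounds on $H(w)$.}
Given the noise, the probability that $w$ equals a codeword $v$ is at most $1$,
and also at most $\prod_{x\in v}\frac{1-\xi_x}{1+\xi_x}$. So it is at most the
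square root of this product. Taking expectations,
\begin{equation}\label{eq:low1}
 \Pr[w=v]\le Z^{|v|}\le2^{-z|v|},\qquad\text{and hence}\qquad H(w)/n\ge qz .
\end{equation}

For a second bound, let $\zeta'_x=X'_xy_x$. Then $(a_x,\zeta'_x)$ has the same law
as $(a_x,\zeta_x)$. Put $J=I(\zeta_x;\zeta'_x\mid a_x)$. We have
\[
 H(w_x\mid a_x,\zeta_x)=H(\zeta'_x\mid a_x,\zeta_x)=1-C-J.
\]
The pairs $(a_x,\zeta_x)$ are independent and $C\ge R$, so
\begin{equation}\label{eq:low2}
 H(w)/n\ge I(w_x;a_x,\zeta_x)\ge R-1+h(q)+J .
\end{equation}

Given $a_x$, the covariance of $\zeta_x$ and $\zeta'_x$ is
$\E[\phi_x^2\mid a_x]-a_x^2$. By the inequalities of Pinsker and Jensen,
$J\ge\frac12(\E\phi_x^2-\E a^2)^2$. Next, \eqref{eq:bayes} gives
$|\phi_x-Y_x|\ge|e_x|(1-a_x^2)/2$, and $e_x$ is independent of $a_x$. Using
Lemma~\ref{lem:dual} and Fact~\ref{fac:channel},
\[
 \E\phi_x^2-\E a^2=\E(\phi_x-Y_x)^2\ge\tfrac14M(1-\E a^2)^2\ge q_0\rho^4/256 .
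\]
Thus $J\ge J_0$.

\paragraph{Comparison.}
Use~\eqref{eq:low2} if $R-1+h(q)\ge0$, and~\eqref{eq:low1} otherwise. In either case
\[
 H(w)/n\ge\big(R-1+h(q)\big)_++\min(J_0,qz).
\]
If $q\ge q_0$, this contradicts~\eqref{eq:up2} by the choice of $\delta$. So
$q<q_0$, and hence $Kq^{3/2}\le qz/2$. Now~\eqref{eq:up1} and~\eqref{eq:low1}
give $q=O(\eps^{10})$. \qed

\subsection{From bits to blocks}

Since $\E\|X-\phi\|^2=2qn$, Lemmas~\ref{lem:primal} and~\ref{lem:stable} give
$\E\|X-\mu(Y)\|^2=O(\eps^{10}n)$. The distance $\|X-\mu(Y)\|=\|\mathbf1-\mu(\xi)\|$
is a $2\eps^{-94}$-Lipschitz function of a Gaussian vector. So it exceeds
$\eps\sqrt n$ with probability at most
$\exp(-\Omega(\eps^{190}n))\le\exp(-\Omega(n^{2/3}))$. The same holds for $X'$.
As $|w|=\|X-X'\|^2/4$, we get
\[
 \Pr\big[|w|>\eps^2n\big]\le\exp(-\Omega(n^{2/3})).
\]

Let $\lfloor\log(1/\eps^2)\rfloor\le j\le r$, so that $j=\Omega(m)$.
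By~\eqref{eq:binom}, $\binom{m-j+1}{\le r-j+1}\le2^{m-j}n^{-\Omega(1)}$. Also
$2^{m-j}\ge n^{1/2-o(1)}$. Theorem~\ref{thm:weights} therefore shows that there
are $2^{o(2^{m-j})}$ codewords with weight in $(2^{m-j-1},2^{m-j}]$, uniformly in
$j$. By~\eqref{eq:low1},
\[
 \Pr\big[0<|w|\le\eps^2n\big]\le m\,2^{-z2^{m-r}/4}.
\]

The maximum likelihood error is at most $\Pr[X'\ne X]=\Pr[w\ne0]$. It is no larger
on the original channel than on the degraded one. For $|A|\le r$, the bits
$U_{<A}$ include all coefficients of degree above $r$. So the MAP guess of $U_A$
errs no more often than maximum likelihood decoding of $\RM(m,r)$, and the error
of successive decoding is at most $n$ times as large. Theorem~\ref{thm:main}
follows with $c=\min(c_1/300,z/10)$. \qed

\section{Limits of the Method}\label{sec:limits}

The small exponent is not only a result of wasteful estimates. In
Lemma~\ref{lem:flats}, take $w$ uniform in $\RM(m,\lfloor D/2\rfloor)$. The left
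side is then $1/2+o(1)$, so $w_B$ must determine at least a $1/2-o(1)$ fraction of
the coordinates. Some translate of an information set has at least that fraction
of its points determined. Hence
\[
 |B|\ge\big(\tfrac12-o(1)\big)\binom m{\le\lfloor D/2\rfloor}=n^{h(D/2m)-o(1)}.
\]
This forces $c_2=O(\gamma^2)$, while our proof of~\eqref{eq:dense} needs $\gamma$
to be small. Reaching the gap $n^{-1/2+o(1)}$ on the BSC, as~\cite{Opt} does for
erasures, would need a further idea. We leave it open.

\section{Remaining Proofs}\label{sec:remaining}

\subsection{Proof of Lemma~\ref{lem:row}}

For a $k$-dimensional subspace $V\subseteq\F_2^{k+j}$, let
$e_V=\E[X_0\mid Y_{V\setminus0}]$. The word $X_V$ is uniform in $\RM(k,d)$. By the
chain rule and transitivity,
\[
 I(Y_0;Y_{V\setminus0})\ge C-2^{-k}I(X_V;Y_V)\ge\eta .
\]
Hence $\theta:=\E e_V^2\ge I(X_0;Y_{V\setminus0})\ge\eta$.

The product $X_0e_V\in[-1,1]$ is a function of the noise on $V\setminus0$. Its
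mean and its second moment both equal $\theta$. Since $e^{-t/2}\le1-t/2+t^2/4$ on
$[-1,1]$, we get $\E e^{-X_0e_V/2}\le e^{-\eta/4}$.

Each nonzero point lies in at most a $2^{-j}$ fraction of the subspaces $V$. Let
$\bar e$ be the average of $e_V$ over all $V$. Finner's inequality gives
\[
 \Pr[X_0\bar e\le0]\le\E\exp(-2^jX_0\bar e/2)\le\exp(-2^j\eta/4).
\]
So the sign of $\bar e$ decodes $X_0$. Translate this rule to every coordinate and
take a union bound. \qed

\subsection{Proof of Corollary~\ref{cor:twin}}

Let $r\in\{r^*-1,r^*\}$ and $R=R(m,r)$, and take $c$ from Theorem~\ref{thm:main}
for $\rho/2$. Reveal each input bit independently with probability $s$, where
$s(1-C)=(R+n^{-c}-C)_+$. The improved channel has capacity at least $R+n^{-c}$.
By Theorem~\ref{thm:main} and Fano's inequality, it leaves at most one bit of
entropy in $X$. Given $Y$, the revealed bits carry at most $ns(1-C)$ bits of
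information. Therefore
\[
 \sum_{|A|\le r}H_A=H(X\mid Y)\le n(R-C)_++n^{1-c}+1 .
\]
The case $r=r^*-1$ bounds the first sum in the corollary. For $r=r^*$, the
identity $\sum_AH_A=n(1-C)$ gives
\[
 \sum_{|A|>r^*}(1-H_A)=H(X\mid Y)-n(R-C)\le n^{1-c}+1.
\]
Decreasing $c$ completes the proof. \qed

\end{document}
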